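\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\bff}{\mathbb{F}}
\newcommand{\sho}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\Ku}{\mathbf{Ku}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

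\title{Thomae Formulas for Two Families of Enriques Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article computes the theta constants of the intermediate Jacobians of quartic double solids and Gushel--Mukai threefolds from the periods of the K3 categories covering their Kuznetsov components. Up to signs and a common factor, the fourth powers of the theta constants which are not identically zero are quasi-pullbacks of Borcherds' modular form $\Phi_{12}$. In particular, a Gushel--Mukai threefold has a vanishing even theta constant if and only if its period lies on the Heegner divisor of discriminant $20$. Also, we determine the quartic double solids with more than one vanishing even theta constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
The Kuznetsov component $\Ku(X)$ of a quartic double solid or a Gushel--Mukai threefold $X$ is an Enriques category, that is, the quotient of a K3 category by an anti-symplectic involution \cite{BP23,KP17}. The article \cite{Liu} compares the moduli spaces of objects on the two sides of this quotient. Here we compare the Hodge structures.

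On the Enriques side one has the intermediate Jacobian $J(X)$, a principally polarized abelian variety of dimension $10$. On the K3 side one has the anti-invariant lattice $T$, whose period varies in a type IV domain $\cD$ of dimension $19$ or $20$. The second determines the first. For quartic double solids this is the Torelli theorem for quartic surfaces, and for Gushel--Mukai threefolds it follows from the work of Debarre and Kuznetsov \cite{DK20}. Both arguments pass through a Torelli theorem, and neither tells what the resulting map to $\cA_{10}$ is.

This article gives a closed formula for that map. It is an analogue of Thomae's formula for hyperelliptic curves, with Borcherds products in place of the products of differences of branch points.

\subsection{Theta constants and Borcherds' form}
We treat two cases in parallel.
\begin{itemize}
\item[(Q)] Let $M=\bp^3$ and $W=H^0(\sho_M(4))$. For $f\in W$, let $X_f$ be the double solid $z^2=f$ and let $Y_f$ be the surface $f=0$. The lattice $T$ is the primitive part of $H^2(Y_f,\bz)$.
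\item[(G)] Let $M=\Gr(2,5)\cap\bp^7$ be the smooth quintic del Pezzo fourfold and $W=H^0(\sho_M(2))$. For $f\in W$, let $X_f$ be the threefold $f=0$ and let $Y_f$ be the Gushel--Mukai fourfold $z^2=f$. The lattice $T$ is the orthogonal complement of $H^4(\Gr(2,5),\bz)$ in $H^4(Y_f,\bz)$, with the sign of the form reversed.
\end{itemize}
Every smooth ordinary Gushel--Mukai threefold occurs in (G) \cite{DK18}. The K3 category covering $\Ku(X_f)$ is $\mathbf{D}^b(Y_f)$ in (Q) and $\Ku(Y_f)$ in (G).

A residue gives a period vector $\omega_f\in T_{\bc}$. There is also a generator $\Omega_f$ of $\det H^{2,1}(X_f)$, canonical up to a constant independent of $f$ (Subsection~\ref{ss-hodge}). The theta characteristics of $J(X_f)$ are the quadratic forms $q$ on $H_3(X_f,\bff_2)$ refining the intersection form, and $524800$ of them are even. Choose a symplectic basis $A_i,B_i$ of $H_3(X_f,\bz)$ with period matrix $\tau$, and set
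$$\Theta_q(f)=\frac{\theta_q(\tau)^8}{\langle\Omega_f,A_1\wedge\dots\wedge A_{10}\rangle^4}.$$
This number does not depend on the basis, by the transformation law of theta constants \cite{Ig72}.

The space $H_3(X_f,\bff_2)$ is naturally a quotient of $T$ (Proposition~\ref{mod2}), so $q$ defines a sublattice
$$K_q=\{x\in T\mid q(x)\equiv x^2/2 \bmod 2\}.$$
It has index two, except for one form $q_0$ in case (Q). For even $q\neq q_0$ we embed $K_q$ in the even unimodular lattice $II_{2,26}$. Restricting Borcherds' form $\Phi_{12}$ to $\cD$, after dividing by the linear factors which vanish on $\cD$, gives a modular form $\Phi_q$ called the \emph{quasi-pullback}.

\subsection{Quartic double solids}
Here $K_q^\perp$ is the root lattice $A_3\oplus D_4$ up to sign, and $\Phi_q$ has weight $30$.

\begin{theorem}[Section~\ref{s-QDS}]\label{main-Q}
There is a constant $c\neq0$ such that the following hold for every smooth quartic double solid $X_f$.
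\begin{enumerate}
\item One has $\Theta_{q_0}(f)=0$, and $\Theta_q(f)=c\,\Phi_q(\omega_f)^2$ for every even $q\neq q_0$.
\item A second even theta constant of $J(X_f)$ vanishes if and only if there is $C\in\Pic(Y_f)$ such that $(\deg C,C^2)$ is $(6,4)$ or $(4,0)$.
\end{enumerate}
\end{theorem}

The general quartics satisfying the two conditions in (2) are the determinants of $4\times4$ matrices of linear forms and of $2\times2$ matrices of quadrics \cite{LLV}.

\subsection{Gushel--Mukai threefolds}
Here $K_q^\perp$ is $A_3\oplus A_3$ up to sign, and $\Phi_q$ has weight $24$. We denote by $\mathscr{D}_{20}$ the Heegner divisor of discriminant $20$ of \cite{DIM15}. It is cut out by the vectors of square $-5$ in the dual lattice $T^\vee$.

\begin{theorem}[Section~\ref{s-GM}]\label{main-G}
There is a constant $c\neq0$ such that
$$\Theta_q(f)=c\,\Phi_q(\omega_f)^2$$
for every smooth ordinary Gushel--Mukai threefold $X_f$ and every even $q$.
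\end{theorem}

\begin{theorem}[Section~\ref{s-GM}]\label{main-null}
Consider any smooth Gushel--Mukai threefold $X$, ordinary or special, and the period $\omega$ of its double EPW sextic.
\begin{enumerate}
\item For a suitable level two structure on $J(X)$, the points $[\theta_q^8]_q$ and $[\Phi_q(\omega)^2]_q$ of $\bp^{524799}$ coincide.
\item An even theta constant of $J(X)$ vanishes if and only if $\omega$ lies on $\mathscr{D}_{20}$.
\item If an even theta constant vanishes, then $\Ku(X)$ is an Enriques category over a K3 surface.
\end{enumerate}
\end{theorem}

We do not determine the constants $c$, nor the signs in the square roots of these formulas.

\subsection{Earlier work and the idea of the proof}
The closest earlier results are due to Yoshikawa and Ma--Yoshikawa \cite{Yo13,MY20}. In their study of analytic torsion, they relate Borcherds products to the product of the even theta constants of the fixed curve of an involution on a K3 surface. The involutions considered here act only on categories, so there is no fixed curve, and we compute the theta constants individually. Nevertheless, the number $20$ was suggested by extrapolating their formula to the lattice $T$.

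Quasi-pullbacks were introduced in \cite{BKPS}. The auxiliary form $\Psi$ below gives one of the Borcherds relations of Laza and O'Grady \cite{LO19}. The theta divisor of a quartic double solid is studied by Voisin \cite{Vo88}, and no novelty is claimed for the vanishing of $\Theta_{q_0}$.

Our proof uses no description of the theta divisor. We restrict to a plane in $\bp(W)$ and pass to a covering surface. There the two sides of the formula are sections of the same line bundle. After the zeros forced by nodal threefolds are removed, an average over all even $q$ shows that the remaining divisor class has negative square. It then follows that the two divisors coincide. Rigidity through negative curves is a familiar device, used for the theta-null divisor on moduli of spin curves in \cite{FV12}.

\subsection{Conventions and organization}
We work over $\bc$ and write $\equiv$ for numerical equivalence of $\bq$-divisors. The following constants are used throughout.
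$$\begin{array}{c|cccccc|c}
 & n&\mu&\delta&\ell&k&w&R\\\hline
\mathrm{(Q)}&19&1&108&15&54&30&A_3\oplus D_4\\
\mathrm{(G)}&20&3/2&126&18&42&24&A_3\oplus A_3
\end{array}$$
They satisfy
\begin{equation}\label{constants}
\delta=2k\mu,\qquad 2\ell=w\mu,\qquad 2w=k+6.
\end{equation}
Section~\ref{s-lattice} introduces the lattices and modular forms. Section~\ref{s-systems} studies the two linear systems, and Section~\ref{s-net} contains the intersection theory. Sections~\ref{s-QDS} and~\ref{s-GM} complete the proofs. The divisors of the quasi-pullbacks are computed in Appendix~\ref{s-app}.

\section{Lattices and modular forms}\label{s-lattice}

\subsection{The lattices}
Let $N=U^{\oplus2}\oplus E_8(-1)^{\oplus2}$. Set $I=N\oplus\bz e_1$ in (Q) and $I=N\oplus\bz e_1\oplus\bz e_2$ in (G), with $e_i^2=-1$. Then $T$ is the sublattice of vectors of even square in $I$; see \cite{DIM15} for (G). It has signature $(2,n)$. One has $T\subset I\subset T^\vee$, and the squares in $T^\vee\setminus I$ are congruent modulo $2$ to $-1/4$ in (Q) and to $-1/2$ in (G).

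A \emph{root} is a vector $r\in T$ with $r^2=-2$. A vector $x\in T^\vee$ is called \emph{short} if $-2<x^2<0$. Let $\cD$ be a component of
$$\{[\omega]\in\bp(T_\bc)\mid(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.$$
A \emph{hyperplane} means a divisor $x^\perp\subset\cD$ with $x\in T^\vee$ and $x^2<0$. Sums of hyperplanes are always taken over vectors up to sign. The vectors orthogonal to a given point of $\cD$ form a negative definite lattice.

Let $\Gamma$ be the group of isometries of $T$ which preserve $\cD$ and act trivially on $T^\vee/T$. The elements congruent to $1$ modulo $8$ form a torsion-free subgroup $\Gamma(8)$. By Eichler's criterion, two primitive vectors of $T^\vee$ with the same square and the same class modulo $T$ are $\Gamma$-equivalent \cite{GHS13}.

\subsection{Quadratic forms}
The space $V=T/(T\cap2T^\vee)\cong N/2N$ is symplectic of dimension $20$ over $\bff_2$. A quadratic form on $V$ will always refine this pairing, and is called \emph{even} if its Arf invariant is zero. For $y\in I$, with $y^2$ odd in case (G), the function
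$$q_y(x)=x^2/2+(x,y)\bmod 2$$
vanishes on $T\cap2T^\vee$ and descends to a quadratic form on $V$. One has $q_y=q_{y'}$ if and only if $y-y'\in2T^\vee$. Let $\cQ$ be the set of even forms, with $q_0$ removed in case (Q).

\begin{lemma}\label{orbits}
The vectors $y\in I$ of square $-5$ form one $\Gamma$-orbit, and their forms $q_y$ are exactly the elements of $\cQ$. In case (Q), the vectors $y\in I\setminus2I$ of square $-4$ form one $\Gamma$-orbit and satisfy $q_y\in\cQ$.

\begin{proof}
Let $t$ be the component of $y$ in $N$. On $N/2N$ one has $q_y(x)=x^2/2+(x,t)$. The form $x^2/2$ is even, so $q_y$ is even exactly when $4$ divides $t^2$. This holds for the vectors in the statement.

Since $-5/4$ is not the square of a vector of $T^\vee$, these vectors are primitive in $T^\vee$. So Eichler's criterion applies, and $q_y\neq q_0$ in case (Q). Conversely, a non-zero class in $N/2N$ with $4\mid t^2$ has a representative with $t^2=-4$, and one takes $y=t+e_1$. For the zero class in case (G), one takes $y=e_1+2e_2$.
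\end{proof}
\end{lemma}

We will use the standard counts
\begin{equation}\label{counts}
\sum_{q\text{ even}}1=1025\cdot2^9,\qquad \sum_{q\text{ even}}(-1)^{q(a)}=2^9\quad(0\neq a\in V).
\end{equation}

\subsection{Two modular forms}
A modular form of weight $m$ is a function of degree $-m$ on the cone over $\cD$, or a section of the $m$-th power of the tautological line bundle. For $q\in\cQ$ consider the following sums over $y\in I$:
$$\cH'_q=\sum_{y^2=-5,\ q_y=q}y^\perp,\qquad\text{and, in case (Q),}\qquad\cH''_q=\sum_{y^2=-4,\ q_y=q}y^\perp.$$
Set $\cH_q=\cH'_q+2\cH''_q$ in (Q) and $\cH_q=\cH'_q$ in (G).

\begin{proposition}[Appendix~\ref{s-app}]\label{forms}
There are modular forms $\Psi$ of weight $k$ and $\Phi_q$ of weight $w$ for $\Gamma(8)$, where $q\in\cQ$, such that
$$\dv\Psi=\sum_{r\text{ root}}r^\perp+\sum_{x\text{ short}}m_xx^\perp,\qquad
\dv\Phi_q=\sum_{r\text{ root},\ q(r)=1}r^\perp+4\cH_q+\sum_{x\text{ short}}m_{q,x}x^\perp$$
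with $m_x\geq12$ and $m_{q,x}\geq0$.
\end{proposition}

The form $\Phi_q$ is constructed for one $q$. The others are normalized by setting $\Phi_{\gamma q}=\Phi_q\circ\gamma^{-1}$ for a choice of elements $\gamma\in\Gamma$, which is possible by Lemma~\ref{orbits}.

\section{The two linear systems}\label{s-systems}
Let $B=\bp(W)$, let $\Delta\subset B$ be the discriminant, and let $B^\circ=B\setminus\Delta$. One of the varieties $X_f$, $Y_f$ is a double cover of $M$, and the loop $e^{i\phi}f$ acts on it by the covering involution. This involution is $-1$ on $H^3(X_f)$ in (Q) and on $T$ in (G). So the corresponding monodromy over $B^\circ$ is defined up to sign. This does not affect period maps, reductions modulo $2$, or $\det H^{2,1}$.

\subsection{Singular members and vanishing cycles}

\begin{lemma}\label{ade}
The pairs $(f,p)\in B\times M$ such that $p$ is a singular point of $\{f=0\}$, not of type $A_1$ or $A_2$, form a set of dimension at most $\dim B-3$.

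\begin{proof}
Let $m=\dim M$. The map $W\to\sho_p/\mathfrak m_p^3$ is surjective for all $p$. So the pairs with Hessian of corank at least two have dimension $\dim B-4$. Also, for $(p,v)\in\bp(T_M)$, being singular at $p$ with $v$ in the kernel of the Hessian imposes $2m+1$ conditions, while $\dim\bp(T_M)=2m-1$.

A singularity of corank one has type $A_2$ unless the cubic term of $f$ vanishes on $v$. It remains to see that this is a new condition for general $(p,v)$. This is clear in (Q). In (G), choose linear forms $l_1,l_2$ on $\bp^7$ such that $l_1$ vanishes at $p$ but not on $v$, and $l_2\in\mathfrak m_p^2$ has quadratic term non-zero on $v$. This is possible since $M$ is not linear. Then $l_1l_2\in\mathfrak m_p^3$ has non-zero cubic term on $v$.
\end{proof}
\end{lemma}

\begin{proposition}\label{mod2}
There is a monodromy invariant symplectic isomorphism $H_3(X_f,\bff_2)\cong V$ which identifies the vanishing cycles of $X_f$ and $Y_f$ along any path to a one-nodal member. Their common class is non-zero.

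\begin{proof}
Take a Lefschetz pencil $f-tg$ and a distinguished system of paths. Let $\alpha_i\in H_3(X_f,\bz)$ and $r_i\in T$ be the vanishing cycles. The $i$-th thimble is a disc in $M$ bounded by the vanishing cycle of $\{f=0\}$, and its preimage in the double cover is the vanishing cycle of the double cover. Two such preimages meet exactly over the intersection points of the boundaries. They meet transversally if the boundaries do and the paths leave $0$ in different directions. Hence $(\alpha_i,\alpha_j)$ and $(r_i,r_j)$ are congruent modulo $2$.

By Lefschetz theory the $r_i$ generate $T$ in (Q), and the $\alpha_i$ generate $H_3(X_f,\bz)$ in (G). So the common Gram matrix has rank $20$ modulo $2$. It follows that both $H_3(X_f,\bff_2)$ and $V$ are the quotient of $\bigoplus_i\bff_2$ by the radical of this matrix. The generators of the monodromy act on both by the same transvections. Finally, the vanishing cycles are conjugate up to sign, so none of them is zero in $V$.
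\end{proof}
\end{proposition}

All markings of $T$ and all level two structures are obtained by parallel transport from one base point, along the same path.

\subsection{The Hodge bundles}\label{ss-hodge}
The local monodromy of $H^3(X_f)$ at a one-nodal member is unipotent. So the canonical extension of $\det H^{2,1}(X_f)$ is defined in codimension one, and gives a line bundle $\lambda$ on $B$.

\begin{proposition}\label{degrees}
One has $\deg\Delta=\delta$ and $\lambda\cong\sho_B(\ell)$.

\begin{proof}
Let $\cX\to\bp^1$ be a family of our threefolds with smooth total space, at most one-nodal fibres and $H^3(\cX,\bq)=0$. Let $F$ be the canonical extension of $H^{2,1}$. According to \cite{Zu79}, the space $H^i(\bp^1,F^\vee)$ is the part of type $(1,2+i)$ in the $i$-th intersection cohomology of the local system $H^3$. The other contributions to $H^*(\cX)$ are of Tate type. So $\chi(F^\vee)=-h^{1,3}(\cX)$, that is,
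$$\deg F=10+h^{1,3}(\cX).$$

In case (G), let $\cX$ be the blow-up of $M$ along the base locus $\Sigma$ of a general pencil. The surface $\Sigma$ is regular with $K_\Sigma=\sho(1)$, $K_\Sigma^2=20$ and $p_g=8$. Hence $\deg F=18$. Noether's formula gives $e(\Sigma)=88$. Since $e(M)=6$ and $e(X_f)=-16$, one has $6+88=2\cdot(-16)+\deg\Delta$, so $\deg\Delta=126$.

In case (Q), one has $\deg\Delta=4\cdot3^3$. Let $\cX$ be the double cover $z^2=s_0^2f+s_1^2g$ of $\bp^3\times\bp^1$, with smooth ample branch divisor $\Sigma$. Its anti-invariant cohomology lies in degree four. The anti-invariant part of the direct image of $\Omega^1_\cX$ is $\Omega^1(\log\Sigma)(-2,-1)$. By the residue sequence its Euler characteristic is $-\chi(\sho(-6,-3))=-20$. So $h^{1,3}(\cX)=20$ and $\deg F=30$. The base is a double cover of a line in $B$, so $\lambda$ has degree $15$.
\end{proof}
\end{proposition}

An isomorphism $\sho_B(\ell)\cong\lambda$ defines the generator $\Omega_f$ used in the introduction. It is homogeneous of degree $-\ell$ in $f$.

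Let $\eta$ be a nowhere vanishing section of $K_M(4)$ in (Q) and of $K_M(3)$ in (G). We define
$$\omega_f=\operatorname{Res}\frac{\eta}{f}\quad\text{in (Q)},\qquad\omega_f=\operatorname{Res}\frac{\eta\wedge dz}{(z^2-f)^2}\quad\text{in (G)},$$
where the second residue is taken in the total space $E$ of $\sho_M(1)$. The vector $\omega_f$ is homogeneous of degree $-\mu$ in $f$.

\begin{lemma}\label{residue}
The vector $\omega_f$ spans the period line in $T_\bc$ whenever $Y_f$ is smooth.

\begin{proof}
This is clear in (Q). In (G), Griffiths' theory of residues shows that $\omega_f$ lies in the line $F^3H^4(Y_f)=H^1(T_{Y_f}(-2))$, where it is a non-zero multiple of the class of the extension
$$0\to T_{Y_f}\to T_E|_{Y_f}\to\sho(2)\to0.$$
The bundle $T_E$ is an extension of the pullback of $T_M$ by $\sho(1)$, and $H^0(M,T_M(-j))=0$ for $j\geq1$ by \cite{Wa83}. So there is no non-zero map $\sho(2)\to T_E|_{Y_f}$, and the extension does not split.
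\end{proof}
\end{lemma}

\subsection{The period maps}

\begin{proposition}\label{fibres}
The period map $B^\circ\to\Gamma\backslash\cD$ is dominant, and all its non-empty fibres are irreducible of dimension $\dim B-n$. In particular, the monodromy group equals $\Gamma$ up to sign.

\begin{proof}
In case (Q) the fibres are the $\mathrm{PGL}_4$-orbits by the Torelli theorem.

In case (G), the varieties $X_f$ and $Y_f$ determine the same Lagrangian $A\subset\wedge^3\bc^6$, which has no decomposable vectors. The ordinary threefolds with a given such Lagrangian are parametrized by an irreducible surface $Y^2_{A^\perp}$, modulo a finite group \cite{DK18}. The period of $Y_f$ is that of the double EPW sextic of $A$ \cite{DK19}, and this period determines $A$ up to $\mathrm{PGL}_6$ \cite{OG15}. Finally, $\Aut(M)$ is connected of dimension $8$ \cite{PV99}. So a fibre is the image of an $\Aut(M)$-torsor over an irreducible surface, hence irreducible of dimension at most $10$. One concludes by $\dim B=30$.

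A dominant morphism with irreducible general fibre is surjective on fundamental groups over a dense open subset. This gives the last assertion.
\end{proof}
\end{proposition}

\section{Intersection theory on a net}\label{s-net}

\subsection{The covering surface}
Let $P\subset B$ be a very general plane. Consider the connected Galois cover of $P\cap B^\circ$ defined by the loops whose monodromy on $T$ lies in $\pm\Gamma(8)$. Let $\tP\to P$ be the normalization of $P$ in this cover, let $G$ be its Galois group, and let $h$ be the pullback of the class of a line. The ramification index along $\Delta$ is two. By Zariski's theorem, Proposition~\ref{fibres} and Lemma~\ref{orbits}, the group $G$ acts transitively on $\cQ$.

By Lemma~\ref{ade}, the local monodromy group on $T$ at any point of $P$ lies in a finite Weyl group. So the local monodromy on $\tP$ is trivial up to sign. Since $\cD$ is a bounded convex domain and $\tP$ is normal, the period map extends to
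$$\wp\colon\tP\to\Gamma(8)\backslash\cD.$$
Let $L$ be the pullback of the tautological line bundle. We denote by $H_q,H'_q,H''_q$ the pullbacks of $\cH_q,\cH'_q,\cH''_q$. For $a\in V$, let $D_a$ be the pullback of $\sum r^\perp$, summed over the roots of class $a$, and let $D=\sum_aD_a$. All of these are effective Cartier divisors.

\begin{proposition}\label{discriminant}
The following statements hold.
\begin{enumerate}
\item The vector $\omega_f$ defines an isomorphism $L^{\otimes2}\cong\sho(2\mu h)$.
\item The divisor $D$ is the reduced preimage of $\Delta$, and $D\equiv kL$.
\item The image of $\wp$ does not meet the hyperplane of any short vector.
\end{enumerate}

\begin{proof}
Let $t=s^2$ be a parameter transverse to $\Delta$ at a one-nodal member, and let $r$ be the vanishing cycle. A class orthogonal to $r$ is represented away from the node, so its pairing with $\omega_f$ is holomorphic in $t$. Near the node, $\omega_f$ is the residue of a unit times
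$$\frac{dx_1\wedge\dots\wedge dx_{2j+1}}{(x_1^2+\dots+x_{2j+1}^2-t)^j},$$
with $j=1$ in (Q) and $j=2$ in (G). Therefore $(\omega_f,r)$ is $s$ times a unit. The limit period is fixed by the reflection in $r$, so it lies on $r^\perp$. Since $(\omega_f,r)$ vanishes only to order one, the holomorphic vector $\omega_f$ cannot vanish at $s=0$. With Lemma~\ref{residue}, this proves (1) in codimension one, hence everywhere.

The pullback of $\Psi$ is non-zero by Proposition~\ref{fibres}, and its divisor has class $k\mu h$. It contains the reduced preimage of $\Delta$, whose class is $\frac12\delta h=k\mu h$. So these two divisors are equal. In particular the divisor of $\wp^*\Psi$ is reduced, and Proposition~\ref{forms} gives (2) and (3).
\end{proof}
\end{proposition}

It also follows that the period of a smooth member of $B$ is orthogonal to no root and no short vector, since otherwise such members would form a divisor, which would meet $P$. In case (G) this is a result of \cite{OG15}.

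\begin{lemma}\label{nodal}
The limit period of a very general member of $\Delta$ lies on only one hyperplane.

\begin{proof}
In case (Q), nodal quartics have $18$ moduli and one applies the Torelli theorem.

In case (G), fix a general point $p\in M$. Let $W_p\subset W$ be the space of sections singular at $p$, and let $W_p^\circ$ be the open subset where $p$ is a node and the only singular point. Let $r$ be the vanishing cycle at $p$. The rational classes in $r^\perp$ which are orthogonal to the very general limit period form a local system $\mathbb H$ on $W_p^\circ$. The loop $e^{i\phi}f$ acts on $\mathbb H$ by $-1$. So $\mathbb H=0$ follows once the meridians of all divisors in $W_p\setminus W_p^\circ$ act trivially, because they generate $\pi_1(W^\circ_p)$.

We claim that a general point $f$ of such a divisor has an $A_1$ or $A_2$ singularity at $p$, and at most one other singular point, which is a node. The first part follows from Lemma~\ref{ade}. For the second, let $C_p\subset M$ be the surface swept out by the lines through $p$. The space $W_p$ contains all products of two linear forms vanishing at $p$. So being singular at a given point of $C_p\setminus\{p\}$ imposes at least four conditions, and the sections with such a singularity have codimension at least two. As $M$ is cut out by quadrics, the projection from $p$ embeds $M\setminus C_p$, and so does $W_p$. If the sections singular somewhere on $M\setminus C_p$ form a divisor, then by biduality the general one has a single node there. This proves the claim.

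A meridian acts by an element of the local Weyl group which preserves $\pm r$. By the claim, it acts on $r^\perp$ trivially or as the reflection in a root $r'\neq\pm r$. If this reflection is non-trivial on $\mathbb H$, then $r'\in\mathbb H$. This is impossible because $D$ is reduced.
\end{proof}
\end{lemma}

\begin{proposition}\label{transitive}
No curve in $\tP$ lies on two distinct hyperplanes. Moreover, the stabilizer $G_q\subset G$ of $q\in\cQ$ permutes transitively the components of $H'_q$, and also those of $H''_q$ in case (Q).

\begin{proof}
By Proposition~\ref{fibres}, the members of $B^\circ$ whose periods lie on two hyperplanes form a countable union of subvarieties of codimension at least two. Together with Lemma~\ref{nodal}, this gives the first assertion. In particular, the divisors $H'_q$ share no component with each other or with $D$.

By Lemma~\ref{orbits}, the vectors of square $-5$ define an irreducible divisor in $\Gamma\backslash\cD$. Each component of its preimage in $B^\circ$ dominates it for dimension reasons. The fibres are irreducible, so this preimage is irreducible or empty, and the same holds for its intersection with $P$. Thus $G$ is transitive on the components of $\sum_qH'_q$. An element which sends one component of $H'_q$ to another must fix $q$. The argument for $H''_q$ is the same.
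\end{proof}
\end{proposition}

For two distinct hyperplanes $x^\perp,y^\perp$ through the period of $p\in\tP$, let $i_p(x,y)>0$ be the local intersection number of the functions $(\omega,x)$ and $(\omega,y)$. It depends only on the plane spanned by $x$ and $y$. Suppose that $C$ is the pullback of a locally finite $\Gamma(8)$-invariant sum of distinct hyperplanes. Each hyperplane is cut out by a section of $L^{-1}$, so
\begin{equation}\label{self}
C^2=-L\cdot C+\sum_{p}\sum_{x^\perp\neq y^\perp}i_p(x,y),
\end{equation}
where the inner sum runs over ordered pairs of hyperplanes of $C$ through $p$.

\subsection{The divisors of the theta constants}
By Proposition~\ref{mod2}, each $\theta_q^8$ is a section of $\lambda^{\otimes4}$ on $\tP\setminus D$. By \eqref{constants} and Propositions~\ref{degrees} and~\ref{discriminant}, the generators $\Omega_f$ and $\omega_f$ define an isomorphism $\lambda^{\otimes4}\cong L^{\otimes2w}$ on $\tP$. For an even form $q$, set
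$$F_q=\frac18\Big(6L+\sum_a(-1)^{q(a)}D_a\Big)\equiv\frac18\Big(2wL-2\sum_{q(a)=1}D_a\Big).$$

\begin{proposition}\label{theta}
In case (Q) the theta constant $\theta_{q_0}$ vanishes identically. In both cases, for every $q\in\cQ$ one has
$$\dv\theta_q^8=2\sum_{q(a)=1}D_a+8Z_q,\qquad\dv\wp^*\Phi_q^2=2\sum_{q(a)=1}D_a+8H_q,$$
where $Z_q$ is a $G_q$-invariant effective $\bq$-divisor with integral coefficients outside $D$. In particular, $Z_q\equiv H_q\equiv F_q$.

\begin{proof}
Near a one-nodal member, choose a symplectic basis such that the vanishing cycle is $mA_1$. The integer $m$ is odd by Proposition~\ref{mod2}. The entries of $\tau$ are holomorphic in $t$, except that $\tau_{11}$ has the additional term $m^2\log t/2\pi i$. The forms normalized on the $A_i$ give a frame of the canonical extension. The terms of the theta series carry the factors $t^{m^2\nu^2/2}$ with $\nu\in\bz+q(A_1)/2$. So $\theta_q^8$ extends holomorphically in $s$, and is divisible by $t=s^2$ when $q(A_1)=1$.

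This proves the first formula for every even $q$ such that $\theta_q$ is not identically zero, and then $F_q$ is numerically equivalent to an effective divisor. In case (Q) all roots satisfy $q_0(r)=1$, so $F_{q_0}\equiv-6L$ and $\theta_{q_0}$ must vanish identically.

The even theta constants have no common zero on the Siegel space, and $G$ is transitive on $\cQ$. So no $\theta_q$ with $q\in\cQ$ vanishes identically. The second formula follows from Propositions~\ref{forms} and~\ref{discriminant}(3).
\end{proof}
\end{proposition}

\begin{corollary}\label{reduction}
Suppose that $Z_q=H_q$ for all $q\in\cQ$. Then there is $c\neq0$ such that $\Theta_q(f)=c\,\Phi_q(\omega_f)^2$ for all $q\in\cQ$ and all $f$ with $X_f$ smooth. In particular, $\Theta_q(f)=0$ if and only if $[\omega_f]$ lies on $\cH_q$.

\begin{proof}
The quotient of the two sides is a meromorphic function on the connected cover of $B^\circ$ defined by $\pm\Gamma(8)$. It has no zeros or poles on $\tP$, so it is constant there. This holds for a very general plane, so the function is a non-zero constant. Analytic continuation along a loop with monodromy $\pm\gamma$ turns the identity for $q$ into the identity for $\gamma q$, so the constant does not depend on $q$. The last assertion follows from Proposition~\ref{forms} and the comment after Proposition~\ref{discriminant}.
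\end{proof}
\end{corollary}

\subsection{Negativity}
The next estimate is the key point of the article.

\begin{proposition}\label{negative}
One has
$$\sum_{q\text{ even}}F_q^2\leq8\,(k^2-1012k+36900)\,L^2.$$
The right hand side is $-118656L^2$ in case (Q) and $-30720L^2$ in case (G).

\begin{proof}
Suppose that two roots $r'\neq\pm r$ with the same class in $V$ are orthogonal to the period of a point of $\tP$. Then the vectors $(r\pm r')/2$ lie in $T^\vee$, and their squares are negative with sum $-2$. So they are short, contrary to Proposition~\ref{discriminant}(3). Hence \eqref{self} gives $D_a^2=-L\cdot D_a$. Using $D\equiv kL$, one gets
$$\sum_aD_a^2=-kL^2,\qquad\sum_{a\neq b}D_a\cdot D_b=(k^2+k)L^2.$$
Also, $D_a\cdot D_b\geq0$ for $a\neq b$ because $D$ is reduced. Since $q(a)+q(b)=q(a+b)+(a,b)$, the counts \eqref{counts} give
\begin{align*}
\frac{64}{2^9}\sum_{q\text{ even}}F_q^2&=1025\Big(36L^2+\sum_aD_a^2\Big)+12L\cdot D+\sum_{a\neq b}(-1)^{(a,b)}D_a\cdot D_b\\
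&\leq\big(1025(36-k)+12k+k^2+k\big)L^2.\qedhere
\end{align*}
\end{proof}
\end{proposition}

\begin{lemma}\label{rigid}
Consider a $G_q$-invariant effective Cartier divisor $C$ on $\tP$ with $C^2<0$, whose components are permuted transitively by $G_q$. Then any $G_q$-invariant effective $\bq$-divisor $Z\equiv C$ is equal to $C$.

\begin{proof}
By invariance $Z=\alpha C+Z'$, where $Z'$ is effective and has no component in common with $C$. Then $(1-\alpha)C^2=Z'\cdot C\geq0$, so $\alpha\geq1$. Intersecting with the ample class $h$ gives $\alpha=1$ and $Z'=0$.
\end{proof}
\end{lemma}

\section{Quartic double solids}\label{s-QDS}
In this section we work in case (Q). The divisor $H_q=H'_q+2H''_q$ has two orbits of components, so we need to estimate them separately. We use the notation
$$\langle H,H'\rangle=\frac1{L^2}\sum_{q\in\cQ}H_q\cdot H'_q,$$
and similarly for the other pairs. All terms of such a sum are equal, because $G$ is transitive on $\cQ$.

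\subsection{Three Noether--Lefschetz divisors}
Let $C_m$ be the pullback to $\tP$ of $\sum y^\perp$, summed over $y\in I$ with $y^2=-m$. Then $C_2=D$, $C_4=\sum_qH''_q$ and $C_5=\sum_qH'_q$ by Lemma~\ref{orbits} and Proposition~\ref{discriminant}(3).

\begin{lemma}\label{NL}
One has $C_3\equiv2508L$, $C_4\equiv38475L$ and $C_5\equiv320112L$.

\begin{proof}
These divisors are $G$-invariant, so they are multiples of $h\equiv L$. By Maulik--Pandharipande \cite{MP13}, the Noether--Lefschetz numbers of discriminants $12$ and $16$ of a Lefschetz pencil of quartics are $5016$ and $76950$. These numbers count $y$ and $-y$ separately, so the first two formulas follow. Using $F_{q_0}\equiv-6L$ and \eqref{counts}, one computes
$$C_5+2C_4\equiv\sum_{q\in\cQ}F_q\equiv64\,(6\cdot1025+54)L+6L=397062L.\qedhere$$
\end{proof}
\end{lemma}

\begin{remark}
The number $320112$ agrees with the degree of the hypersurface of linear determinantal quartics found in \cite{LLV}.
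\end{remark}

\begin{proposition}\label{two-components}
One has $(H''_q)^2<0$ and $H_q\cdot H'_q<0$ for every $q\in\cQ$.

\begin{proof}
Let $y^\perp\neq y'^\perp$ be two hyperplanes of $\cH'_q$, or two hyperplanes of $\cH''_q$, through the period of $p\in\tP$. Then $y-y'\in T\cap2T^\vee=2I$. So $x_\pm=(y\pm y')/2$ are orthogonal vectors of $I$ whose squares are negative with sum $y^2$. Neither is short. Hence their squares are $-2$ and $-3$ in the first case, and both $-2$ in the second. The unordered pair $\{x_+^\perp,x_-^\perp\}$ determines $\{y^\perp,y'^\perp\}$, and $i_p(y,y')=i_p(x_+,x_-)$.

We now sum \eqref{self} over $q$. For $H'_q$, the local terms add up to at most $2D\cdot C_3$. For $H''_q$, they add up to at most the local terms for $D$, whose sum is $D^2+L\cdot D=2970L^2$. So Lemma~\ref{NL} gives
$$\langle H',H'\rangle\leq-320112+2\cdot54\cdot2508=-49248,$$
$$-38475\leq\langle H'',H''\rangle\leq-38475+2970<0.$$
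Proposition~\ref{negative} gives $\langle H,H\rangle\leq-118656-36=-118692$. Since $H_q-H'_q=2H''_q$, one concludes
\begin{align*}
2\langle H,H'\rangle&=\langle H,H\rangle+\langle H',H'\rangle-4\langle H'',H''\rangle\\
&\leq-118692-49248+153900<0.\qedhere
\end{align*}
\end{proof}
\end{proposition}

\subsection{The formula}

\begin{proof}[Proof of Theorem~\ref{main-Q}]
One has $Z_q\cdot H'_q=H_q\cdot H'_q<0$. So $Z_q$ contains a component of $H'_q$, and then all of them by Proposition~\ref{transitive}. The period map of smooth quartics is a submersion, so $H'_q$ is reduced. The coefficients of $Z_q$ along it are integers. Hence $Z_q-H'_q$ is effective, and it is numerically equivalent to $2H''_q$. Lemma~\ref{rigid} gives $Z_q-H'_q=2H''_q$. Now (1) follows from Proposition~\ref{theta} and Corollary~\ref{reduction}.

By the same corollary, a second theta constant vanishes exactly when $\omega_f$ is orthogonal to a vector of $I$ of square $-5$ or $-4$. The vectors of $I$ orthogonal to $\omega_f$ are the projections to $T_\bq$ of the classes $C\in\Pic(Y_f)$ of even degree, and the projection has square $C^2-(\deg C)^2/4$. After adding a multiple of the hyperplane class, one may assume that $\deg C$ is $4$ or $6$. This gives (2).
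\end{proof}

\section{Gushel--Mukai threefolds}\label{s-GM}
In this section we work in case (G).

\subsection{The formula}

\begin{proof}[Proof of Theorem~\ref{main-G}]
The group $G$ is transitive on the even forms, so Propositions~\ref{theta} and~\ref{negative} give $H_q^2<0$ for each of them. The components of $H_q=H'_q$ form one $G_q$-orbit by Proposition~\ref{transitive}. So $Z_q=H_q$ by Lemma~\ref{rigid}, and one concludes by Corollary~\ref{reduction}.
\end{proof}

The same corollary identifies the theta constants that vanish.

\begin{corollary}\label{which}
For a smooth ordinary Gushel--Mukai threefold $X_f$, the vanishing even theta constants of $J(X_f)$ are exactly the $\theta_{q_y}$ with $y\in T^\vee$, $y^2=-5$ and $(y,\omega_f)=0$.
\end{corollary}

\subsection{Special threefolds and K3 surfaces}

\begin{proof}[Proof of Theorem~\ref{main-null}]
The polarized intermediate Jacobian of a smooth Gushel--Mukai threefold depends only on its Lagrangian \cite{DK20}. Each such Lagrangian comes from an ordinary threefold $X_f$ \cite{DK18}, and $[\omega_f]$ is the period of the double EPW sextic \cite{DK19}. So (1) and (2) follow from Theorem~\ref{main-G} and Corollary~\ref{which}.

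The conclusion of (3) holds for all special threefolds \cite{KP17}, so let $X=X_f$. By \cite{PPZ22}, the lattice $T$ is the orthogonal complement in the Mukai lattice of $\Ku(Y_f)$ of two orthogonal algebraic classes $\lambda_1,\lambda_2$ of square $2$. Moreover, $\Ku(Y_f)$ is the derived category of a K3 surface once the lattice of Hodge classes contains a hyperbolic plane. Take $y$ as in Corollary~\ref{which}. The Mukai lattice is even and unimodular, so it contains the Hodge class
$$v=y+\tfrac12(3\lambda_1+\lambda_2).$$
One has $v^2=0$ and $(v,\lambda_2)=1$, so $v$ and $\lambda_2$ span a hyperbolic plane.
\end{proof}

\begin{remark}
For a very general special threefold with branch K3 surface $(S,H)$, the double EPW sextic is the moduli space of sheaves on $S$ with Mukai vector $(2,-H,2)$. Its primitive cohomology is the orthogonal complement of $(1,0,-1)$ and $(2,-H,2)$ in the Mukai lattice of $S$; see \cite[Section 6]{Liu}. So Theorem~\ref{main-null} computes the theta constants of $X$ from the periods of $S$.
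\end{remark}

\appendix
\section{Quasi-pullbacks of Borcherds' form}\label{s-app}

\subsection{The general construction}
Borcherds' form $\Phi_{12}$ has weight $12$ on the domain of $II_{2,26}$, and its divisor is the sum of the hyperplanes of the vectors of square $-2$ \cite{Bo95}. Let $K$ be an even lattice of signature $(2,n)$, let $R'$ be a positive definite even lattice of rank $26-n$, and let $\varphi\colon K^\vee/K\to R'^\vee/R'$ be an isomorphism of discriminant quadratic forms. Gluing $K$ and $R'(-1)$ along $\varphi$ gives $II_{2,26}$.

\begin{theorem}[\cite{BKPS}; see also \cite{GHS13}]\label{quasi}
The quasi-pullback of $\Phi_{12}$ to the domain of $K$ is a non-zero modular form of weight $12+\frac12\#\{v\in R'\mid v^2=2\}$. It has character $\det$ for the isometries of $K$ which preserve the domain and act trivially on $K^\vee/K$. Its divisor is
$$\sum_{x\in K^\vee,\ x^2<0}m(x)\,x^\perp,\qquad m(x)=\#\{v\in\varphi(x)\mid v^2=2+x^2\}.$$
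\end{theorem}

In particular, a vector $x$ of square $-2$ has $m(x)=1$ if it lies in $K$, and $m(x)=0$ otherwise. The lattices $K$ used below satisfy $2T\subset K\subset T$ and $4K^\vee\subset T$. So the resulting forms are modular for $\Gamma(8)$, with trivial character.

\subsection{The form $\Psi$}
Take $K=T$ and $R'=D_{26-n}$. The lattices $D_7$ and $D_6$ have $84$ and $60$ roots, so the weight is $k$. The non-trivial classes of $D_m^\vee/D_m$ have minimal squares $1$, $m/4$, $m/4$, attained by $2m$, $2^{m-1}$, $2^{m-1}$ vectors. So $m(x)\geq12$ for every short $x$, and the first formula of Proposition~\ref{forms} follows.

\subsection{The form $\Phi_q$}
Take $K=K_q$ and $R'=R$. The lattice $R$ has $36$ roots in (Q) and $24$ roots in (G), so the weight is $w$. A root $r$ lies in $K_q$ exactly when $q(r)=1$.

The two generators of $A_3^\vee/A_3$ have four minimal vectors of square $3/4$, and the class of order two has minimal square $1$. Each non-trivial class of $D_4^\vee/D_4$ has eight minimal vectors of square $1$. So the remaining $x$ with $m(x)\neq0$ have square $-5/4$, $-1$, $-1/4$, or in case (G) also $-1/2$. Every $x\in K^\vee$ of square $-5/4$ has $m(x)=4$. It remains to construct $\varphi$ and to identify these vectors.

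In case (Q), let $u,u'$ be the standard basis of one summand $U$ and let $q=q_{u'}$. Then $K^\vee/K$ is generated by $u$, $u'/2$ and $e_1/2$. The element $e_1/2+u+u'/2$ has order four and square $3/4$. Its orthogonal complement consists of $0$ and the three classes
$$e_1+u,\qquad e_1+u'/2,\qquad u+u'/2,$$
all of odd square. This gives $\varphi$ with $R=A_3\oplus D_4$, and these three classes correspond to the non-trivial classes of $D_4$. One has
$$2K^\vee=\{y\in I\mid q_y=q\text{ or }q_y=q_0\}.$$
Set $y=2x$. The vectors with $x^2=-5/4$ correspond to the $y$ with $y^2=-5$ and $q_y=q$, and contribute $4\cH'_q$. A vector with $x^2=-1$ either lies in $I$ and is short, or lies in one of the last two classes above. The vectors of the latter kind correspond to the $y$ with $y^2=-4$ and $q_y=q$, and contribute $8\cH''_q$. If $x^2=-1/4$, then $y$ is short.

In case (G), let $q=q_{e_1}$, so that $K=N\oplus2\bz e_1\oplus2\bz e_2$. The group $K^\vee/K$ is the orthogonal sum of the cyclic groups generated by $e_1/2+e_2$ and $e_1+e_2/2$. Both have order four and square $3/4$ modulo $2$. This gives $\varphi$ with $R=A_3\oplus A_3$. The vectors of odd square in $2K^\vee$ are exactly those with $q_y=q$. So the vectors with $x^2=-5/4$ contribute $4\cH'_q$. If $x^2$ is $-1$ or $-1/2$, then the coefficients of $e_1$ and $e_2$ in $2x$ have the same parity, so $x$ lies in $T^\vee$ and is short. If $x^2=-1/4$, then $2x$ is short.

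This completes the proof of Proposition~\ref{forms}.

\end{document}
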